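# Reflections and prescribed differences: proofs of the Kézdy–Snevily and Bacher conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for 0 < k < n and any integers d₁,…,d_k there is a permutation π of {1,…,k} for which the sums dᵢ + π(i) are distinct modulo n. This is the Kézdy–Snevily conjecture. We also determine all lists of differences of near-perfect matchings in cyclic groups of odd order. This proves Bacher's seating couples conjecture and the stronger Meszka–Pasotti–Pellegrini conjecture. For prime moduli these statements follow from Dyson's constant term identity. For general moduli we use a reflection argument, whose algebraic counterpart resembles Good's recurrence.

## 1. Results and previous work

### Distinct sums

**Theorem A.** *Let 0 < k < n and let d₁,…,d_k be integers, not necessarily distinct. There is a permutation π of {1,…,k} such that d₁+π(1),…,d_k+π(k) are pairwise distinct modulo n.*

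Snevily [Sn] conjectured this in 1999. The range is best possible, since the list (0,…,0,1) fails for k = n ≥ 2. For arbitrary lists, the theorem was known in three cases:

- k = n−1, by M. Hall [Ha];
- n prime, by Alon [Al];
- 2k ≤ n+1, by Kézdy and Snevily [KS] (see also [SY]).

A different conjecture of Snevily, proved in [DKSS] for cyclic groups and by Arsovski [Ar] in general, covers odd n when the dᵢ are distinct modulo n. The recent theorem of Hao and Ning [HN] allows repetitions and arbitrary sets in place of {1,…,k}, but requires k to be less than the least prime factor of n.

### Seating couples

**Theorem B.** *Let v = 2m+1 and let d₁,…,d_m be nonzero elements of ℤ_v. The set ℤ_v∖{0} can be partitioned into pairs {xᵢ, xᵢ+dᵢ}, 1 ≤ i ≤ m, if and only if, for each positive divisor t of v, at most (v−t)/2 of the dᵢ are multiples of t. In particular, such a partition exists whenever all dᵢ are units.*

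The last sentence is Bacher's conjecture; see [PM]. Preissmann and Mischler [PM] proved it for prime v, and Karasev and Petrov [KP] derived that case from Dyson's identity. Kohen and Sadofschi Costa [KSC] proved the analogue for units modulo an even number.

The full statement is the Meszka–Pasotti–Pellegrini conjecture, formulated by Pasotti and Pellegrini [PP]. They proved necessity. They proved sufficiency for v ≤ 23 and for special lists, such as those with at most two distinct edge lengths; see [MPP] for a summary. The corresponding problem for 𝔽₂ⁿ was recently solved by Zabokritskiy [Za], by computing the 2-adic valuation of a Pfaffian coefficient.

### Other groups

**Theorem C.** *Let G be a finite abelian group whose Sylow 2-subgroup is cyclic or trivial. Suppose that 2m < |G|, and that 2m ≤ |G|−|G|/p for every odd prime p dividing |G|. Then for any nonzero d₁,…,d_m ∈ G there are pairwise disjoint pairs {xᵢ, xᵢ+dᵢ}.*

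This proves the "special service" conjecture of Hollmann, Khathuria, Riet and Skachek [HKRS] for all abelian groups of odd order and all cyclic groups, the case ℤ₂ being trivial. They had proved it for groups of prime order and for 4m ≤ |G|+3.

Our proofs use only two outside results: P. Hall's marriage theorem, and the theorem of M. Hall stated in Section 3.

## 2. The recurrence

Good's proof [Go] of Dyson's identity rests on the Lagrange interpolation formula

$$\Delta(u_1,\dots,u_h)=\sum_{k=1}^h\Delta(u_1,\dots,u_{k-1},0,u_{k+1},\dots,u_h),\tag{G}$$

where Δ is the Vandermonde determinant. Sills [Si] exploited the fact that the resulting recurrence holds for every coefficient of the Dyson product. Together with boundary conditions, it determines the "disturbed" coefficients near the constant term. An identity resembling (G) holds for the coefficients of a product that generates matchings.

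Let G be a finite abelian group and let s ∈ G. We use two settings.

- **Ordinary setting.** The vertex set is V = G. An edge of type d ≠ 0 is a pair {x, x+d}. Put σ_s(x) = s−x.
- **Bipartite setting.** The vertex set V consists of two copies X and Y of G. An edge of type d joins x ∈ X to x+d ∈ Y. The map σ_s sends x in either copy to s−x in the other copy.

In both settings σ_s is an involution, and it maps edges of type d to edges of type d.

A *matching of type* L = (d₁,…,d_m) is a list of pairwise disjoint edges whose i-th edge has type dᵢ. If one exists, L is *realizable*. The uncovered vertices of a matching are its *holes*.

Take anticommuting variables z_x, x ∈ V. Put ω_d = Σ_x z_x z_{x+d}, with x ∈ X and x+d ∈ Y in the bipartite setting. For h = |V|−2m, define W by

$$z_{u_1}\cdots z_{u_h}\,\omega_{d_1}\cdots\omega_{d_m}=W(u_1,\dots,u_h)\prod_{x\in V}z_x ,$$

where the last product is taken in a fixed order. Thus W is a signed count of the matchings with holes u₁,…,u_h.

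The derivation z_x ↦ z_{σ_s x} annihilates every ω_d, because sums of the form Σ_{x+y=c} z_x z_y vanish. It multiplies ∏z_x by the number f of fixed points of σ_s. Hence

$$f\cdot W(u_1,\dots,u_h)=\sum_{k=1}^hW(u_1,\dots,u_{k-1},\sigma_su_k,u_{k+1},\dots,u_h).\tag{R}$$

In the ordinary setting with |G| odd we have f = 1, and (R) has exactly the form of (G). Both identities express the fact that a linear map acts as a derivation on the top exterior power by its trace.

A signed count may vanish even though matchings exist. We therefore use (R) term by term: a matching that contributes to one term can be transformed into a matching that contributes to another. The following lemma is the precise form we need, and we prove it directly. Its switching operation is related to M. Hall's exchange algorithm [Ha], whose constant-sum invariant is made explicit in [HKRS].

**Lemma 1 (termwise recurrence).** *Let M be a matching of type L with hole set U, and let σ = σ_s. There is a partition of U into blocks of size one or two with the following property. For every union S of blocks, the sets U∖S and σ(S) are disjoint, and their union is the hole set of a matching of type L. In the bipartite setting, each block consists of one vertex of X and one of Y.*

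*Proof.* Let Γ be the multigraph on V formed by the edges of M and the pairs {x, σx} with x ≠ σx. All degrees are at most two, and holes have degree at most one. Each component therefore contains at most two holes. The blocks are the nonempty hole sets of the components.

Let C be the vertex set of the components that meet S. Then σ(C) = C, and no edge of M leaves C. Replace each edge of M inside C by its image under σ. The result is a matching of type L whose holes are σ(S) inside C and U∖S outside C.

In the bipartite setting, Γ is bipartite and every vertex lies on a σ-edge. A component containing a hole is thus an alternating path that begins and ends with σ-edges. Both its ends are holes. Its length is odd, so they lie in different copies of G. ∎

## 3. Proof of Theorem A

We first show that the exchanges supplied by Lemma 1 always lead to an interval.

Fix h ≥ 1. An *exchange family* is a nonempty family 𝓕 of ordered pairs of h-element subsets of ℤ with the following two properties.

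**(T)** If (A,B) ∈ 𝓕, then (A+t, B+t′) ∈ 𝓕 for all integers t and t′.

**(E)** For each (A,B) ∈ 𝓕 there is a bijection φ: A → B such that, for every S ⊆ A,

$$\big((A\setminus S)\cup\varphi(S),\ (B\setminus\varphi(S))\cup S\big)\in\mathcal F.$$

Property (E) resembles strong base orderability of matroids, and the next proof is modelled on the classical straightening of products of minors.

**Proposition 2.** *Every exchange family contains a pair (A,B) in which A consists of h consecutive integers.*

*Proof.* We may assume h ≥ 2. For (A,B) ∈ 𝓕, list the elements as a₁ < … < a_h and b₁ < … < b_h. Put

$$c_i=a_i+b_i,\qquad \alpha_i=a_{i+1}-a_i,\qquad \gamma_i=c_{i+1}-c_i .$$

Thus α and γ−α are the gap vectors of A and B, and every γᵢ is at least 2. For 1 ≤ j ≤ h−1 put

$$\Phi_j=\sum_{i\le j<l}(c_l-c_i)=j(c_1+\dots+c_h)-h(c_1+\dots+c_j).\tag{1}$$

These are nonnegative integers that depend only on γ. Choose a member of 𝓕 for which (Φ₁,…,Φ_{h−1}) is lexicographically least, and fix its vector γ.

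Let 𝒜 be the set of gap vectors α of the members of 𝓕 with this γ. By (T), if α ∈ 𝒜, then *every* pair with gap vectors α and γ−α belongs to 𝓕. Taking S = A in (E) shows that

$$\alpha\in\mathcal A\ \Longrightarrow\ \gamma-\alpha\in\mathcal A.\tag{2}$$

We prove the following statement by induction on j, for 0 ≤ j ≤ h−1.

> **P(j).** A vector in 𝒜 remains in 𝒜 when its first j entries are changed to arbitrary integers satisfying 1 ≤ αᵢ ≤ γᵢ−1.

Statement P(h−1) gives (1,…,1) ∈ 𝒜, which proves the proposition. Statement P(0) is trivial.

Assume P(j−1). It suffices to show that if α ∈ 𝒜 and α_j ≥ 2, then decreasing α_j by one gives a vector in 𝒜. Indeed, by (2) we can then also increase α_j by one whenever α_j ≤ γ_j−2, and P(j) follows.

*Interlacing the first j elements.* Define c₁,…,c_j by c_j = 1 and c_{i+1}−cᵢ = γᵢ. Put

$$a_i=\lfloor c_i/2\rfloor,\qquad b_i=\lceil c_i/2\rceil\qquad(1\le i\le j).$$

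For j ≤ i < h, continue with a_{i+1} = aᵢ+αᵢ and b_{i+1} = bᵢ+γᵢ−αᵢ.

Since γᵢ ≥ 2, both sequences are strictly increasing. Their gap vectors add up to γ, and the gap vector of A = {aᵢ} agrees with α in positions j,…,h−1. By P(j−1), the pair (A,B), with B = {bᵢ}, belongs to 𝓕. Moreover,

$$a_1\le b_1\le a_2\le b_2\le\dots\le a_j=0<b_j=1,\qquad a_l,b_l\ge2\quad(l>j).\tag{3}$$

Here we used bᵢ ≤ aᵢ+1 ≤ a_{i+1} for i < j, and α_j ≥ 2.

*The bijection respects the first j elements.* Let φ be given by (E) for this pair. Suppose that φ(aᵢ) = b_l with i ≤ j < l. Exchanging these two elements gives a pair (A′,B′) ∈ 𝓕 with the same multiset union as (A,B). We mark its data with primes.

Let r ≤ j. By (3), c₁+…+c_r is the sum of the 2r smallest members of that multiset. The number c′₁+…+c′_r is a sum of 2r of its members. Hence

$$c'_1+\dots+c'_r\ \ge\ c_1+\dots+c_r .$$

For r = j the inequality is strict. Indeed, the 2j smallest members are all at most 1, whereas A′ has only j−1 elements that are at most 1, so a′_j ≥ 2.

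The total sum of the elements is unchanged. Thus (1) gives Φ′_r ≤ Φ_r for r < j and Φ′_j < Φ_j. This contradicts minimality. Consequently φ maps {a₁,…,a_j} onto {b₁,…,b_j}.

*Changing the j-th gap.* Exchanging these two sets shows that 𝓕 contains

$$\big(\{b_1,\dots,b_j,a_{j+1},\dots,a_h\},\ \{a_1,\dots,a_j,b_{j+1},\dots,b_h\}\big).$$

By (3), both sets are listed in increasing order, so γ is unchanged. The j-th gap of the first set is α_j−1, and its later gaps are α_{j+1},…,α_{h−1}. By P(j−1), we may reset its first j−1 gaps to α₁,…,α_{j−1}. This proves P(j). ∎

**Proof of Theorem A.** We use the bipartite setting with G = ℤ_n and L = (d₁,…,d_k). Put h = n−k ≥ 1.

M. Hall's theorem [Ha] states that if d₁,…,d_n are elements with sum zero in an abelian group of order n, then the group has an ordering x₁,…,x_n for which the xᵢ+dᵢ are distinct. Since k < n, we can extend L to such a list. Hence L is realizable. Every matching of type L has h holes in X and h holes in Y.

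Let 𝓕 consist of the pairs (A,B) of h-element sets of integers with the following property: for some s ∈ ℤ_n, there is a matching of type L whose holes in X are the residues of A, and whose holes in Y are the residues of s−B. This family is nonempty.

Translating such a matching by t gives the hole sets A+t and (s+t+t′)−(B+t′), for any t′. This proves (T).

For (E), apply Lemma 1 with σ_s. Its blocks define a bijection φ: A → B, with a ∈ X and s−φ(a) ∈ Y in the same block. The image of that block under σ_s consists of φ(a) ∈ X and s−a ∈ Y. Reflecting the blocks indexed by S ⊆ A therefore performs exactly the exchange in (E). Each of the resulting sets represents h distinct residues, so each has h elements.

By Proposition 2 and (T), some member of 𝓕 has A = {k+1,…,n}. The corresponding matching covers exactly the residues 1,…,k in X. Let π(i) ∈ {1,…,k} be the end in X of its i-th edge. Then π is a permutation, and the other ends π(i)+dᵢ are distinct modulo n. ∎

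## 4. Inserting an edge

From now on we use the ordinary setting. We write (L,d) for the list L with d appended.

**Lemma 3.** *Let a and b be distinct holes of a matching of type L with hole set U, and let d ≠ 0. Put U₀ = U∖{a,b}. At least one of the following holds.*

1. *Neither a+d nor b+d lies in U₀, and some matching of type L has hole set U₀ ∪ {a+d, b+d}.*
2. *Some matching of type (L,d) covers at most one vertex of U₀.*

*Proof.* Apply Lemma 1 with s = a+b+d, so that σa = b+d and σb = a+d. Reflect the block S containing a. If S = {a,b}, we obtain the first alternative.

Otherwise b ∈ U∖S and b+d ∈ σ(S) are both holes of the new matching, and we add the edge {b, b+d}. All vertices of U₀∖S remain uncovered, because σ(S) is disjoint from U∖S. Finally, |S∩U₀| ≤ 1. ∎

**Lemma 4.** *Suppose that a matching of type L has at least three holes, two of which differ by a multiple of d ≠ 0. Then (L,d) is realizable.*

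*Proof.* Let a, b, c be distinct holes with c = a+td, where t ≥ 1. If (L,d) is not realizable, the first alternative of Lemma 3 always holds. Apply it successively to (a,b), (a+d,b+d), and so on. The set U₀ stays the same and contains c. The t-th application gives a+td ∉ U₀, a contradiction. ∎

**Proof of Bacher's conjecture.** A matching in ℤ_{2m+1} with fewer than m edges has at least three holes. If d is a unit, any two holes differ by a multiple of d. Lemma 4 therefore lets us insert the units d₁,…,d_m one at a time. Finally, translate the matching so that its single hole is 0. ∎

**Proof of Theorem C.** List first those dᵢ whose order is a power of two, arranged by nondecreasing order. Insert the terms one at a time. Before dᵢ is inserted there are at least |G|−2m+2 ≥ 3 holes. By Lemma 4, it suffices to find two holes in one coset of ⟨dᵢ⟩.

If an odd prime p divides the order of dᵢ, there are more than |G|/p ≥ [G:⟨dᵢ⟩] holes, so two lie in one coset.

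Otherwise all earlier terms lie in ⟨dᵢ⟩, since the Sylow 2-subgroup is cyclic. Each coset of ⟨dᵢ⟩ has even size and no edge leaves it. Each coset thus contains an even number of holes, and some coset contains at least two. ∎

We need two further consequences of these lemmas.

**Lemma 5.** *Let |G| be odd. If (e₁,…,e_m) is realizable and 0 ≠ eᵢ ∈ ⟨dᵢ⟩ for all i, then (d₁,…,d_m) is realizable.*

*Proof.* Every matching in G has a hole. Deleting the edge of type eᵢ therefore leaves at least three holes, two of which differ by a multiple of dᵢ. Apply Lemma 4, and do this for each i in turn. ∎

In the next lemma, the subgroup H plays the role of a blossom in Edmonds's matching algorithm.

**Lemma 6.** *Let G = H ⊕ ⟨d⟩ with d ≠ 0. Let M be a matching of type L with exactly three holes, exactly one of which lies in H. Suppose that no edge of M has exactly one end in H. Then (L,d) is realizable.*

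*Proof.* Let M₀ consist of the edges inside H, and let M₁ consist of the others. The hole set of M₁ is H ∪ {a,b}, where a,b ∉ H.

Apply Lemma 3 repeatedly, starting from M₁ and (a,b), with U₀ = H. Since a+td ∈ H for some t ≥ 1, the first alternative cannot hold every time. We thus obtain a matching with the types of M₁ and one extra edge of type d, covering at most one vertex of H.

The matching M₀ misses one vertex of H. Translate it within H so that it avoids the covered vertex, if there is one, and take the union of the two matchings. ∎

## 5. Proof of Theorem B

For a subgroup K of an abelian group G of odd order, put

$$\rho_G(K)=\tfrac12\big(|G|-[G:K]\big).$$

Write L∩K for the sublist of terms of L that lie in K. Call L *admissible* if |L∩K| ≤ ρ_G(K) for every subgroup K. In particular, an admissible list has no zero terms and has length at most (|G|−1)/2. Call it *full* if its length is (|G|−1)/2.

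For t dividing v, the multiples of t form the subgroup of index t in ℤ_v. The condition in Theorem B is therefore admissibility. It is necessary: an edge with difference in K lies inside a coset of K, and each coset contains at most (|K|−1)/2 disjoint edges.

A *character class* of G is a pair {χ, χ⁻¹} of nontrivial complex characters. It *detects* d if χ(d) ≠ 1. Exactly ρ_G(K) classes are nontrivial on K.

**Lemma 7.** *Let t ≥ 1 be an integer, and suppose that |L∩K| ≤ tρ_G(K) for every subgroup K. Then each term of L can be assigned a class that detects it, with each class used at most t times. Consequently L splits into t admissible lists.*

*Proof.* The classes that detect some term of a sublist L′ are exactly those nontrivial on K = ⟨L′⟩. Since |L′| ≤ tρ_G(K), the marriage theorem applies with t copies of every class.

Split L according to which copy is used. Within each part, the terms lying in a subgroup K are assigned distinct classes nontrivial on K. Each part is therefore admissible. ∎

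We now show that **every admissible list in a cyclic group of odd order is realizable**. Theorem B follows by translating the single hole of a full matching to 0.

Suppose that there is a counterexample, and take |G| minimal. Appending generators of G makes the list full while keeping it admissible and non-realizable. Among the full counterexamples in G, choose L so that the sum of the orders of its terms is minimal. By Bacher's conjecture, proved above, |G| is composite.

### Step 1. The inequalities are strict for 0 < K < G

Suppose that |L∩K| = ρ_G(K) for a nontrivial proper subgroup K.

For J ≤ K we have ρ_G(J) = [G:K]ρ_K(J). By Lemma 7, L∩K splits into [G:K] lists that are admissible in K. For J ≥ K we have

$$\rho_G(J)-\rho_G(K)=\rho_{G/K}(J/K),$$

so the images of the remaining terms form an admissible list in G/K. By the minimality of |G|, all these lists are realizable.

Lift each edge of the matching in G/K to an edge of the required type in G. The lifted edges cover at most one vertex in each coset of K. Each of the [G:K] matchings in K has a hole, so we can translate it into its own coset while avoiding the covered vertex. This realizes L, a contradiction.

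### Step 2. Every term has prime order

Otherwise, replace a term of composite order by a multiple of it that has prime order. The counts |L∩K| are unchanged for K = 0 and K = G, and the other counts increase by at most one. By Step 1, the new list is admissible. It is realizable by the choice of L. Lemma 5 then realizes L, a contradiction.

Thus L lies in the subgroup K generated by the elements of prime order. Since L is full, ρ_G(G) ≤ ρ_G(K), and so K = G. Hence |G| is squarefree. Write

$$G=H\oplus P,\qquad |H|=p_1\cdots p_r,\qquad |P|=q,$$

where p₁,…,p_r,q are distinct odd primes and r ≥ 1.

Let μᵢ be the number of terms of L of order pᵢ. The *order* of an edge will mean the order of its difference. By Lemma 5, it suffices to construct a matching with one hole that has μᵢ edges of order pᵢ for each i, all its other edges having order q.

Put I = {1,…,r}. For S ⊆ I, let p_S = ∏_{i∈S} pᵢ, let H_S be the subgroup of order p_S, and put

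$$\rho(S)=\rho_H(H_S)=\frac{|H|}{2}\Big(1-\frac1{p_S}\Big).$$

For a vector x ∈ ℤʳ write x(S) = Σ_{i∈S} xᵢ. Let εᵢ denote the i-th unit vector.

### Step 3. A decomposition of μ

We claim that μ = x+y for nonnegative integer vectors x and y satisfying

$$x(I)=\rho(I),\qquad x(S)\le\rho(S),\qquad y(S)\le(q-1)\rho(S)\qquad(S\subseteq I).\tag{4}$$

Since L is full, Lemma 7 with t = 1 gives a bijection between its terms and the character classes of G. The ρ(I) classes that are trivial on P cannot detect terms of order q, so they are assigned to terms in H. Let x count these terms according to their orders, and let y count the other terms in H.

Among the classes that are nontrivial on H_S, exactly ρ(S) are trivial on P and exactly (q−1)ρ(S) are not. This proves (4).

### Step 4. Adjusting parities

Choose a decomposition satisfying (4) in which y has as few odd entries as possible. Call S *x-tight* if x(S) = ρ(S), and *y-tight* if y(S) = (q−1)ρ(S).

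If neither of S and T contains the other, then

$$\rho(S)+\rho(T)-\rho(S\cup T)-\rho(S\cap T)=\frac{|H|}{2p_{S\cap T}}\Big(1-\frac1{p_{S\setminus T}}\Big)\Big(1-\frac1{p_{T\setminus S}}\Big)>0.$$

On the other hand, x(S)+x(T) = x(S∪T)+x(S∩T). By (4), S and T cannot both be x-tight. Thus the x-tight sets form a chain. The same holds for the y-tight sets.

The chain of y-tight sets, which includes ∅, divides I into layers. These are the differences of consecutive sets in the chain and the complement of its largest set. Every y-tight set has even y-sum. Hence every layer, except possibly that complement, contains an even number of indices at which y is odd.

Suppose that y has at least two odd entries. Then some layer contains distinct indices i and j with yᵢ and y_j odd. No y-tight set contains just one of them. Since the x-tight sets form a chain, we may name the two indices so that no x-tight set contains i without j. Replace x and y by

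$$x+\varepsilon_i-\varepsilon_j\qquad\text{and}\qquad y-\varepsilon_i+\varepsilon_j .$$

No tight sum increases, so (4) still holds. The vectors remain nonnegative, because yᵢ is odd and x_j ≥ ρ(I)−ρ(I∖{j}) > 0. The number of odd entries has decreased, a contradiction.

So y has at most one odd entry. If it has none, put w = y/2. If its only odd entry is y_j, then j lies in no y-tight set, and we put w = (y+ε_j)/2. In both cases w is a nonnegative integer vector with

$$w(S)\le\frac{q-1}{2}\,\rho(S)\qquad(S\subseteq I).\tag{5}$$

### Step 5. The construction

By (4) and the minimality of |G|, the group H has a matching F₀ with xᵢ edges of order pᵢ for each i. Since x(I) = (|H|−1)/2, it has exactly one hole.

Take a list in H consisting of wᵢ terms of order pᵢ for each i. By (5) and Lemma 7, it splits into (q−1)/2 admissible lists. Again by minimality, these are realized by matchings F₁,…,F_{(q−1)/2} in H.

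Write P∖{0} = {±t₁,…,±t_{(q−1)/2}}. Form a matching M in G from:

- the edges of F₀;
- the edges of F_l+t_l and F_l−t_l, for every l ≥ 1;
- the edge {u+t_l, u−t_l}, for every l ≥ 1 and every hole u ∈ H of F_l.

The matching M has exactly one hole, which lies in H, and no edge leaves H. It has xᵢ+2wᵢ edges of order pᵢ, and all its other edges have order q.

If y has no odd entry, then x+2w = μ and M is the required matching.

Otherwise x+2w = μ+ε_j and w_j ≥ 1. Delete an edge of order p_j outside H. Then apply Lemma 6 with d a generator of P. The resulting matching has one hole and μᵢ edges of order pᵢ for every i, and its other edges have order q.

In both cases Step 2 shows that L is realizable. This contradiction proves Theorem B. ∎
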